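\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{(-\Delta)^{\alpha}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cR}{\mathcal{R}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title{Blow-up rate and Liouville theorems for the subcritical fractional semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u_t+(-\Delta)^{\alpha}u=|u|^{p-1}u$, $0<\alpha\le1$, in the whole Sobolev subcritical range of $p$. We prove that every finite time blow-up is of type I. This holds in all dimensions, for solutions of any sign, in $\R^n$ and in every open set with the Dirichlet condition. The closest earlier result for $\alpha<1$, due to Deng, Sire, Wei and Wu, covers $\alpha=1/2$, $n\le4$ and a smaller range of $p$. For $0<\alpha<1$ we also prove that there is no positive bounded entire solution in $\R^n$ or in a half-space, and we obtain universal bounds for nonnegative solutions. The proofs use no monotonicity formula. They rest on a local energy inequality and an iteration over scales which is linear in the energy.
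\end{abstract}

\section{Introduction}\label{intro}

This paper deals with the semilinear heat equation with fractional diffusion
\begin{equation}\label{FH}
\left\{\begin{aligned}
&u_t+\La u=|u|^{p-1}u &&\text{in }\Omega\times(0,T),\\
&u=0 &&\text{in }(\R^n\setminus\Omega)\times(0,T),\\
&u|_{t=0}=u_0\in L^\infty(\Omega),
\end{aligned}\right.
\end{equation}
where $u$ is real valued, $0<\alpha\le1$, $p>1$, and $\Omega\subset\R^n$ ($n\ge1$) is a nonempty open set, possibly $\R^n$ itself. The operator $\La$ is the Fourier multiplier with symbol $|\xi|^{2\alpha}$. If the maximal existence time $T$ is finite, comparison with the equation $y'=y^p$ gives $\|u(t)\|_\infty\ge((p-1)(T-t))^{-1/(p-1)}$. The blow-up is said to be of \emph{type I} if
$$
\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_\infty<\infty,
$$
and of \emph{type II} otherwise. The Sobolev exponent is
$$
p_S=\frac{n+2\alpha}{n-2\alpha}\quad\text{if }n>2\alpha,\qquad p_S=\infty\quad\text{if }n\le2\alpha .
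$$

For $\alpha=1$ and $p<p_S$ there is an extensive theory. Giga and Kohn \cite{GK} proved that blow-up in convex domains is of type I if $u\ge0$ or $(3n-4)p<3n+8$. Giga, Matsui and Sasayama \cite{GMS1,GMS2} reached all $p<p_S$ for sign-changing solutions. Smooth non-convex domains were treated only recently, by Miura, Takahashi and Zhanpeisov \cite{MTZ}. For nonnegative solutions, Pol\'a\v cik, Quittner and Souplet \cite{PQS2} showed that bounds independent of the initial data follow from the nonexistence of positive bounded solutions defined for all $(x,t)\in\R^n\times\R$. This Liouville theorem was proved for all $p<p_S$ by Quittner \cite{Q}. The proofs in \cite{GK,GMS1,GMS2,MTZ,Q} depend on the Gaussian weighted energy of Giga and Kohn.

For $\alpha<1$ no exact counterpart of that energy is available, and much less is known. Deng, Sire, Wei and Wu \cite{DSWW} found a monotonicity formula for $\alpha=1/2$ in $\R^n$. They deduced that blow-up is of type I if $n\le4$ and $p<p_*(n)$, where $p_*(n)$ is an explicit exponent below $p_S$. The Liouville theorem holds for $p\le1+2\alpha/n$, because then every positive solution blows up \cite{Su}. To our knowledge, both the type I estimate and the Liouville theorem in the full range $p<p_S$ have remained open. We prove both.

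Our approach shares the use of a local energy inequality with the partial regularity theory of fluids with fractional dissipation. Following Caffarelli, Kohn and Nirenberg \cite{CKN} and Tang and Yu \cite{TY}, Ren, Wang and Wu \cite{RWW} localize the energy of the fractional MHD system with the fractional heat kernel and compare dimensionless quantities at two scales. Their main observation is that the cubic terms of the local energy inequality should be estimated as if they were quadratic. The resulting recursion
\begin{equation}\label{scheme}
E(\lambda\rho)\le\tfrac12E(\rho)+\text{const}
\end{equation}
is linear, and so it can be iterated from an arbitrarily large initial value. In \cite{RWW} the linearity comes from a smallness hypothesis on the dissipation or on the velocity. We show that for \eqref{FH} the superquadratic term $|u|^{p+1}$ can be estimated linearly with no such hypothesis, because of its sign in the evolution of the $L^2$ norm. The contraction in \eqref{scheme} then comes from the exponent
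\begin{equation}\label{sigma}
\sigma=2\alpha\,\frac{p+1}{p-1}-n,
\end{equation}
which is positive exactly when $p<p_S$.

From now on $0<\alpha\le1$ and $1<p<p_S$. By a solution we mean a mild solution which is bounded on compact time intervals (Definition \ref{defi}). No decay in $x$ is assumed. Our first result is a regularity criterion at one scale.

\begin{theorem}\label{the1.1}
There are constants $C,\kappa>0$, depending only on $n,\alpha,p$, with the following property. Let $\Omega\subset\R^n$ be open, and let $u$ be a solution in $\Omega\times(0,2)$ such that
\begin{equation}\label{cond}
M:=\sup_{x_0\in\R^n}\int_0^1\int_{B(x_0,1)}|u|^{p+1}\,dx\,dt<\infty .
\end{equation}
Then
$$
\|u(t)\|_\infty\le C(1+M)^{\kappa}\,(2-t)^{-\frac1{p-1}},\qquad 1\le t<2 .
$$
\end{theorem}

\begin{remark}
Unlike an $\varepsilon$-regularity criterion, Theorem \ref{the1.1} allows $M$ to be large. Smallness is replaced by the information that the solution exists up to time $2$.
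\end{remark}

\begin{theorem}\label{the1.2}
Let $\Omega\subset\R^n$ be open, and let $u$ be a solution of \eqref{FH} on $[0,T)$ with $T<\infty$. Then
\begin{equation}\label{typeI}
\|u(t)\|_\infty\le C\,(T-t)^{-\frac1{p-1}},\qquad 0\le t<T,
\end{equation}
where $C$ depends only on $n,\alpha,p$ and an upper bound for $T\|u_0\|_\infty^{p-1}$. In particular, every finite time blow-up is of type I.
\end{theorem}

\begin{remark}
Theorem \ref{the1.2} removes the restrictions $\alpha=1/2$, $n\le4$, $p<p_*(n)$ and $\Omega=\R^n$ of \cite{DSWW}. For $\alpha=1$ it extends \cite{GMS2,MTZ} to open sets with no boundary regularity, with a constant independent of $\Omega$. The condition $p<p_S$ cannot be dropped, since type II blow-up occurs at $p=p_S$ in certain dimensions; see \cite{Sch} for $\alpha=1$ and \cite{CWZ} for $\alpha<1$.
\end{remark}

Let us explain why no monotonicity formula is needed. We keep the weight frozen at one scale $\rho$. The weighted energy is then not monotone, but after a correction by the weighted $L^2$ norm its upper bound grows only by a fixed factor in time $\rho^{2\alpha}$. Passing to the scale $\lambda\rho$ gains a factor $\lambda^\sigma$, which beats any fixed loss. This gives \eqref{scheme}, and hence a bound at all scales. The same gain makes the dimensionless norm of $u_t$ small at small scales, and this turns the bound into a pointwise one.

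For nonnegative solutions the dependence on the initial data can be removed.

\begin{theorem}\label{the1.3}
Let $0<\alpha<1$, and let $\Omega$ be $\R^n$, a half-space, or a bounded $C^1$ domain. There is $C=C(n,\alpha,p,\Omega)$ such that every nonnegative solution in $\Omega\times(0,T)$, $0<T\le\infty$, satisfies
\begin{equation}\label{univ}
\|u(t)\|_\infty\le C\Big(\delta_\Omega+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\Big),\qquad 0<t<T .
\end{equation}
Here $\delta_\Omega=1$ if $\Omega$ is bounded and $\delta_\Omega=0$ otherwise, and the last term is absent if $T=\infty$.
\end{theorem}

\begin{theorem}\label{the1.4}
Let $0<\alpha<1$, and let $\Omega$ be $\R^n$ or a half-space. The only nonnegative solution in $\Omega\times\R$ is $u\equiv0$.
\end{theorem}

\begin{remark}
In $\R^n$ with $n>2\alpha$, Theorems \ref{the1.3} and \ref{the1.4} fail at $p=p_S$, since a multiple of $(1+|x|^2)^{-(n-2\alpha)/2}$ is then a steady state. For $\alpha=1$ the corresponding results are those of \cite{PQS2,Q}.
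\end{remark}

The additional ingredient in these two theorems is an estimate at fixed time. There is no positive steady state, so a nonnegative solution cannot concentrate unless $u_t$ is large nearby. A covering argument then bounds $\int u^{p+1}$ by a power less than one of $\int u_t^2$. Thus the dissipation in the local energy inequality controls all the other terms.

The paper has three further sections. Section \ref{sec2} contains the definition of solutions, the local energy inequality, the decay estimates for dimensionless quantities and the estimate at fixed time. Section \ref{sec3} proves Theorem \ref{the1.1} by induction on scales. Theorems \ref{the1.2}--\ref{the1.4} are deduced in Section \ref{sec4}. An appendix justifies the weighted form of the equation.

\medskip
\noindent{\bf Notations:} $B(x,r)$ is the open ball with centre $x$ and radius $r$, and $B(r)=B(0,r)$. Functions on $\Omega$ are extended by zero, and space integrals without a domain are over $\R^n$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^n)$, $\langle\cdot,\cdot\rangle$ for the product of $L^2$, and $\|f\|_{q,\mathrm{ul}}=\sup_x\|f\|_{L^q(B(x,1))}$. Our weights are
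$$
\omega(x)=(1+|x|^2)^{-\frac{n+2\alpha}4},\qquad \omega_{x_0,r}(x)=\omega\Big(\frac{x-x_0}r\Big).
$$
Note that $\omega^2\in L^1(\R^n)$ and that $\omega_{x_0,r}$ is nondecreasing in $r$. The letters $C$ and $c$ denote positive constants which may change from one occurrence to the next. They depend only on $n,\alpha,p$, except in Lemma \ref{slice} and the proof of Theorem \ref{the1.3}, where they may also depend on $\Omega$.

\section{Preliminaries}\label{sec2}

Let $\fa(f,g)=\langle(-\Delta)^{\alpha/2}f,(-\Delta)^{\alpha/2}g\rangle$ for $f,g\in H^\alpha(\R^n)$. If $\alpha<1$, then
\begin{equation}\label{form}
\fa(f,g)=\frac{c_{n,\alpha}}2\iint\frac{(f(x)-f(y))(g(x)-g(y))}{|x-y|^{n+2\alpha}}\,dx\,dy .
\end{equation}
This formula also defines $\fa(f,g)$ when $f\in H^\alpha_{\rm loc}\cap L^\infty$ and $g\in H^\alpha$ has bounded support. Let $V$ be the closure of $C_c^\infty(\Omega)$ in $H^\alpha(\R^n)$. Let $A$ be the self-adjoint operator in $L^2(\Omega)$ associated with $\fa$ on $V$, and put $S(t)=e^{-tA}$.

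We denote by $\Gamma_t$ the kernel of $e^{-t\La}$ in $\R^n$. It is a probability density, and
\begin{equation}\label{kernel}
\Gamma_t(x)\le C\,t^{-\frac n{2\alpha}}\,\omega^2\big(t^{-\frac1{2\alpha}}x\big).
\end{equation}
For $\alpha<1$ the reverse inequality holds with another constant \cite{BG}. The semigroup $S(t)$ is that of the corresponding process killed on leaving $\Omega$ (see \cite[Section 4.4]{FOT}). Hence it has a nonnegative kernel bounded by $\Gamma_t(x-y)$. This kernel defines $S(t)f$ whenever $\omega f\in L^2(\Omega)$, in particular for bounded $f$, and
\begin{equation}\label{dom}
|S(t)f|\le\Gamma_t*|f| .
\end{equation}

\begin{definition}\label{defi}
Let $I$ be an interval. A measurable function $u$ is a solution in $\Omega\times I$ if $\|u(t)\|_\infty$ is bounded on compact subsets of $I$ and
\begin{equation}\label{duh}
u(t)=S(t-s)u(s)+\int_s^tS(t-\tau)\big(|u|^{p-1}u\big)(\tau)\,d\tau\qquad\text{for all }s<t\text{ in }I .
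\end{equation}
\end{definition}

By the contraction principle, every $u_0\in L^\infty(\Omega)$ generates a unique maximal solution. If $u$ is a solution in $\Omega$, then
\begin{equation}\label{scal}
r^{\frac{2\alpha}{p-1}}\,u(x_0+rx,\,t_0+r^{2\alpha}t)
\end{equation}
is a solution in $r^{-1}(\Omega-x_0)$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{weq}
There is a linear operator $\cR:H^\alpha(\R^n)\to L^2(\R^n)$, depending only on $n$ and $\alpha$, which satisfies
\begin{equation}\label{comm}
\|\cR v\|_2^2\le C_*\big(\fa(v,v)+\|v\|_2^2\big)
\end{equation}
and has the following property. If $u$ is a solution on an open interval $I$, then $v=\omega u$ belongs to $C^1(I;L^2(\Omega))\cap C(I;D(A))$ and
\begin{equation}\label{veq}
v_t+Av=\omega|u|^{p-1}u+\cR v\quad\text{in }\Omega .
\end{equation}
If $\alpha<1$, then at every time
\begin{equation}\label{weak}
\fa(u,\varphi)=\int\big(|u|^{p-1}u-u_t\big)\varphi\quad\text{for all }\varphi\in V\text{ with bounded support}.
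\end{equation}
If in addition $u\ge0$, then
\begin{equation}\label{sub}
\int u\,\La\varphi\le\int(u^p-u_t)\varphi\quad\text{for all }0\le\varphi\in C_c^\infty(\R^n),
\end{equation}
with equality when $\varphi$ is supported in $\Omega$.
\end{lemma}

To a solution $u$, with $v=\omega u$, we attach the functions of time
$$
L=\int\omega^2u^2,\qquad G=\fa(v,v),\qquad P=\int\omega^2|u|^{p+1},\qquad D=\int\omega^2u_t^2 .
$$
Since $\omega^2$ is integrable, the H\"older and Young inequalities give
\begin{equation}\label{LP}
L\le CP^{\frac2{p+1}},\qquad L\le\varepsilon P+C_\varepsilon\quad(\varepsilon>0).
\end{equation}
The first inequality of the following lemma is our local energy inequality. Its right hand side is linear in the energy. The way we bound $L$ goes back to \cite{CL,GK}.

\begin{lemma}\label{lei}
There are constants $\gamma,\beta,c_0>0$, depending only on $n,\alpha,p$, such that the corrected energy
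$$
\Phi=\frac12G-\frac1{p+1}P-\gamma L
$$
of any solution satisfies
\begin{align}
\Phi'+\tfrac12D&\le\beta\Phi+C,\label{loc}\\
c_0P&\le L'+(p+3)\Phi+C,\label{Llow}\\
G&\le-L'+C(P+1).\label{Lup}
\end{align}
Moreover, if the solution exists on $[t_1,t_2)$ and $\Phi\le Y$ there for some $Y\ge1$, then
\begin{equation}\label{ode}
c_0P(t)\le L'(t)+CY,\qquad L(t)\le CY^{\frac2{p+1}}+C(t_2-t)^{-\frac2{p-1}}\qquad(t_1\le t<t_2).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{weq} and the boundedness of $u$ on compact time intervals, the functions $L,G,P$ are $C^1$, with $G'=2\langle Av,v_t\rangle$ and $P'=(p+1)\langle\omega|u|^{p-1}u,v_t\rangle$. Put $J=\frac12G-\frac1{p+1}P$. Multiplying \eqref{veq} by $v_t$ and by $v$, we get
$$
J'=-D+\langle\cR v,v_t\rangle,\qquad L'=-2G+2P+2\langle\cR v,v\rangle .
$$
By \eqref{comm}, $2|\langle\cR v,v\rangle|\le\varepsilon G+C_\varepsilon L$. The choice $\varepsilon=1$ and \eqref{LP} give \eqref{Lup}. The choice $\varepsilon=\frac{p-1}2$ and the identity $G=2J+\frac2{p+1}P$ give
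\begin{equation}\label{LJ}
L'\ge-\frac{p+3}2G+2P-CL=-(p+3)J+\frac{p-1}{p+1}P-CL .
\end{equation}
Similarly,
\begin{equation}\label{JJ}
J'+\frac12D\le\frac{C_*}2(G+L)=C_*J+\frac{C_*}{p+1}P+\frac{C_*}2L .
\end{equation}
Define $\gamma$ by $\gamma\frac{p-1}{p+1}=1+\frac{C_*}{p+1}$, and put $\beta=C_*+\gamma(p+3)$. Since $\Phi=J-\gamma L$, inequalities \eqref{LJ} and \eqref{JJ} yield
$$
\Phi'+\tfrac12D\le\beta J-P+CL\le\beta\Phi-P+CL .
$$
Now \eqref{loc} follows from \eqref{LP}. Substituting $J=\Phi+\gamma L$ in \eqref{LJ} and using \eqref{LP} again, we obtain \eqref{Llow} with $c_0=\frac{p-1}{2(p+1)}$.

The first part of \eqref{ode} is immediate from \eqref{Llow}. Together with \eqref{LP} it gives $L'\ge2cL^{(p+1)/2}-CY$ on $[t_1,t_2)$. If $cL(t)^{(p+1)/2}\le CY$, the second part holds at $t$. Otherwise $L$ increases on $[t,t_2)$ and satisfies $L'\ge cL^{(p+1)/2}$ there. Since $L$ is finite on $[t,t_2)$, integration gives $L(t)\le C(t_2-t)^{-2/(p-1)}$.
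\end{proof}

For $z_0=(x_0,t_0)$ we introduce two quantities which are invariant under \eqref{scal}:
\begin{align*}
E(z_0,r)&=r^{\sigma-2\alpha}\int_{t_0-2r^{2\alpha}}^{t_0-r^{2\alpha}}\int\omega_{x_0,r}^2\,|u|^{p+1}\,dx\,dt,\\
E_*(z_0,r)&=r^{\sigma}\int_{t_0-r^{2\alpha}}^{t_0-\frac12r^{2\alpha}}\int\omega_{x_0,r}^2\,u_t^2\,dx\,dt .
\end{align*}
Both time intervals stay away from $t_0$, which may be a blow-up time.

\begin{lemma}\label{decay}
Let $u$ be a solution on $(t_0-2\rho^{2\alpha},t_0)$ with $E(z_0,\rho)<\infty$, and let $0<\mu\le\rho$. Then
\begin{align}
E(z_0,\mu)&\le C\Big(\frac\mu\rho\Big)^{\sigma}E(z_0,\rho)+C\Big(\frac\rho\mu\Big)^{n},\label{dec1}\\
E_*(z_0,\rho)&\le C\big(1+E(z_0,\rho)\big).\label{dec2}
\end{align}
If $2\mu^{2\alpha}\le\rho^{2\alpha}$, then also
\begin{equation}\label{dec3}
E(z_0,\mu)\le C\Big(\frac\mu\rho\Big)^{\sigma}\bigg[1+E(z_0,\rho)+\Big(\frac\rho\mu\Big)^{2\alpha}\rho^\sigma\int_{t_0-2\mu^{2\alpha}}^{t_0-\mu^{2\alpha}}\int\omega_{x_0,\rho}^2\,u_t^2\bigg].
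\end{equation}
\end{lemma}

\begin{proof}
By scaling we take $z_0=(0,0)$ and $\rho=1$. Put $Y=1+\int_{-2}^{-1}P\,dt=1+E(z_0,1)$ and $h=\mu^{2\alpha}$. Since $\omega_{0,\mu}\le\omega$,
\begin{equation}\label{cmp}
E(z_0,\mu)\le\frac{\mu^\sigma}h\int_{-2h}^{-h}P\,dt .
\end{equation}

We first bound $\Phi$ from above. There is $t'\in(-2,-\frac32)$ with $P(t')\le2Y$, and hence $L(t')\le CY$. Integrating \eqref{Lup} over $(t',-1)$ gives $\int_{-3/2}^{-1}G\,dt\le CY$. Thus $\Phi(t'')\le\frac12G(t'')\le CY$ for some $t''\in(-\frac32,-1)$. By \eqref{loc} and Gronwall's inequality,
\begin{equation}\label{Phiup}
\Phi\le CY\quad\text{on }[-1,0).
\end{equation}
Therefore \eqref{ode} holds with $t_1=-1$ and $t_2=0$.

Let $h\le\frac12$. Integrating the first part of \eqref{ode} and using the second, we find
$$
c_0\int_{-2h}^{-h}P\,dt\le L(-h)+ChY\le CY^{\frac2{p+1}}+Ch^{-\frac2{p-1}}+ChY .
$$
Young's inequality gives $Y^{2/(p+1)}\le hY+h^{-2/(p-1)}$. Hence
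\begin{equation}\label{avg}
\frac1h\int_{-2h}^{-h}P\,dt\le CY+Ch^{-\frac{p+1}{p-1}}=CY+C\mu^{-\sigma-n}.
\end{equation}
For $\frac12<h\le1$ we have $(-2h,-h)\subset(-2,-\frac12)$, so \eqref{avg} follows from the case $h=\frac12$ and the definition of $Y$. Now \eqref{cmp} gives \eqref{dec1}.

Next we integrate \eqref{Llow} over $(-\frac12,-\frac14)$. Since $L(-\frac14)\le CY$ by \eqref{ode}, there is $s\in(-\frac12,-\frac14)$ with $\Phi(s)\ge-CY$. By \eqref{loc} and \eqref{Phiup},
$$
\frac12\int_{-1}^{s}D\,dt\le\Phi(-1)-\Phi(s)+CY\le CY,
$$
which proves \eqref{dec2}.

Finally, $L'\le L+D\le\frac{c_0}2P+C+D$. Thus \eqref{ode} gives $P\le C(Y+D)$ on $[-1,0)$. Inserting this in \eqref{cmp} proves \eqref{dec3}.
\end{proof}

The rest of this section is needed only for Theorems \ref{the1.3} and \ref{the1.4}. We use two known elliptic Liouville theorems. Part (a) is contained in Li \cite[Theorem 1.4]{Li}; see also \cite{CLO}. Part (b) is due to Fall and Weth \cite{FW}, who prove it up to the larger Sobolev exponent of dimension $n-1$.

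\begin{lemma}\label{ell}
Let $0<\alpha<1$ and $1<p<p_S$.

{\rm(a)} If $n>2\alpha$, the equation $w=|x|^{2\alpha-n}*w^p$ has no positive bounded solution in $\R^n$.

{\rm(b)} Let $\Pi$ be an open half-space. If $0\le w\in L^\infty(\R^n)$ vanishes outside $\Pi$ and solves $\La w=w^p$ in $\Pi$ in the sense of distributions, then $w=0$.
\end{lemma}

The proof of the next lemma uses the doubling argument of \cite{PQS1}. It also uses the fact, observed in \cite{DJXY}, that the tails of nonnegative functions may leave a constant in a blow-up limit of $\La$.

\begin{lemma}\label{slice}
Let $\alpha$ and $\Omega$ be as in Theorem \ref{the1.3}. There are constants $K\ge1$ and $C$ such that every nonnegative solution in a translate of $\lambda\Omega$, $\lambda\ge K$, satisfies at every time
\begin{equation}\label{PD}
P\le C(1+D)^{\frac{p+1}{2p}} .
\end{equation}
\end{lemma}

\begin{proof}
We fix the time and omit it. Define the concentration scale
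$$
\ell(x)=\sup\Big\{r>0:\ r^\sigma\int_{B(x,r)}u^{p+1}\le1\Big\}.
$$
Since $u$ is bounded, $\inf\ell>0$. The defining inequality holds for $r\le\ell(x)$, with equality at $r=\ell(x)$ if this number is finite. We claim that $K$ can be chosen so that
\begin{equation}\label{claim}
\ell(x)\le1\quad\Longrightarrow\quad\ell(x)^{\sigma+2\alpha}\int_{B(x,K\ell(x))}u_t^2\ge\frac1K .
\end{equation}

\emph{Step 1: rescaling.} Suppose that for every $k\in\mathbb N$ the claim fails with $K=3k$, for some solution and some point $x$. Start from $y=x$. As long as there is $z$ with $|z-y|\le k\ell(y)$ and $\ell(z)<\ell(y)/2$, replace $y$ by $z$. The process stops because $\inf\ell>0$. The final point satisfies $\ell(y)\le\ell(x)$, $|y-x|\le2k\ell(x)$, and $\ell(z)\ge\ell(y)/2$ for $|z-y|\le k\ell(y)$.

We apply \eqref{scal} with centre $y$ and $r=\ell(y)$. Let $w_k$ and $g_k$ be the rescaled solution and its time derivative at the given time, and let $\Omega_k$ be the rescaled domain. Since $\sigma+2\alpha>0$ and $B(y,k\ell(y))\subset B(x,3k\ell(x))$,
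\begin{equation}\label{wk}
\int_{B(1)}w_k^{p+1}=1,\qquad\int_{B(z,1/2)}w_k^{p+1}\le2^\sigma\quad(|z|\le k),\qquad\int_{B(k)}g_k^2\le\frac1k .
\end{equation}
Each $\Omega_k$ meets $B(1)$ and is a translate of a dilate of $\Omega$ by a factor at least $3k$. Hence, along a subsequence, $\Omega_k$ converges to a set $\Pi$ which is $\R^n$ or an open half-space. This means that compact subsets of $\Pi$ eventually lie in $\Omega_k$, and compact subsets of $\R^n\setminus\overline\Pi$ eventually lie outside $\Omega_k$.

\emph{Step 2: compactness.} For $\varphi\in C_c^\infty(\R^n)$ the function $\omega^{-2}\La\varphi$ is continuous, and
\begin{equation}\label{tail}
\omega^{-2}(x)\,\La\varphi(x)\to-c_{n,\alpha}\int\varphi\qquad\text{as }|x|\to\infty .
\end{equation}
Fix $0\le\varphi\in C_c^\infty(\Pi)$ with $\varphi\not\equiv0$. For large $k$, the equality case of \eqref{sub} and \eqref{wk} give $\int w_k\La\varphi\ge-C$. By \eqref{tail} and the local bounds \eqref{wk}, it follows that
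\begin{equation}\label{tb}
\sup_k\int w_k\,\omega^2<\infty .
\end{equation}
Let $\zeta\in C_c^\infty(B(R))$. Taking $\zeta^2w_k$ as test function in \eqref{weak}, we get
$$
\fa(\zeta w_k,\zeta w_k)=\int\zeta^2w_k(w_k^p-g_k)+\frac{c_{n,\alpha}}2\iint\frac{w_k(x)w_k(y)(\zeta(x)-\zeta(y))^2}{|x-y|^{n+2\alpha}}\,dx\,dy .
$$
The part of the double integral over $B(2R)\times B(2R)$ is at most $C_\zeta\int_{B(2R)}w_k^2$. The remaining part is at most $C_\zeta\int_{B(R)}w_k\int w_k\omega^2$. Thus $(w_k)$ is bounded in $H^\alpha_{\rm loc}$. Since $p<p_S$, a subsequence converges in $L^{p+1}_{\rm loc}$ to some $w\ge0$. This limit vanishes outside $\Pi$, and
$$
\int_{B(1)}w^{p+1}=1,\qquad\|w\|_{p+1,\mathrm{ul}}<\infty .
$$

\emph{Step 3: the limit equation.} By \eqref{tb} and Fatou's lemma, we may assume that $c_{n,\alpha}\int(w_k-w)\omega^2\to b\ge0$. By \eqref{tail} and the local convergence,
$$
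\int w_k\La\varphi\to\int w\La\varphi-b\int\varphi .
$$
Passing to the limit in \eqref{sub}, we obtain
\begin{equation}\label{lim}
\int w\La\varphi\le\int(w^p+b)\varphi\quad\text{for }0\le\varphi\in C_c^\infty(\R^n),
\end{equation}
with equality if $\varphi$ is supported in $\Pi$. Fix $0\le\varphi\in C_c^\infty(B(1))$ with integral $1$. For $R\ge1$ choose a ball $B(x_R,R)\subset\Pi$ and put $\varphi_R=\varphi((\cdot-x_R)/R)$. Since $\La\varphi_R\le0$ outside this ball,
$$
bR^n\le\int w\La\varphi_R\le CR^{-2\alpha}\int_{B(x_R,R)}w\le CR^{n-2\alpha}.
$$
Hence $b=0$.

The mollifications $w_\varepsilon$ are bounded with all their derivatives, and by \eqref{lim} they satisfy $\La w_\varepsilon\le(w^p)_\varepsilon$. We insert this in the identity $w_\varepsilon-\Gamma_t*w_\varepsilon=\int_0^t\Gamma_s*\La w_\varepsilon\,ds$ and let $\varepsilon\to0$. The result is
\begin{equation}\label{wmild}
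w\le\Gamma_t*w+\int_0^t\Gamma_s*w^p\,ds\qquad(t>0),
\end{equation}
with equality if $\Pi=\R^n$.

\emph{Step 4: the contradiction.} Splitting $\Gamma_s$ at $|x|=1$ and using \eqref{kernel} and Young's convolution inequality, we have
$$
\|\Gamma_s*f\|_{q_2,\mathrm{ul}}\le Cs^{-\frac n{2\alpha}(\frac1{q_1}-\frac1{q_2})}\|f\|_{q_1,\mathrm{ul}},\qquad0<s\le1,\quad1\le q_1\le q_2\le\infty .
$$
Suppose that $\|w\|_{q,\mathrm{ul}}<\infty$ for some $q\ge p+1$. Then \eqref{wmild} with $t=1$ gives $\|w\|_{\tilde q,\mathrm{ul}}<\infty$ for every $\tilde q\in[q,\infty]$ with $\frac1{\tilde q}>\frac pq-\frac{2\alpha}n$. Moreover
$$
\frac pq-\frac{2\alpha}n\le\frac1q-\eta,\qquad\eta:=\frac{2\alpha}n-\frac{p-1}{p+1}>0 .
$$
After finitely many steps we find that $w$ is bounded. If $\Pi$ is a half-space, this contradicts Lemma \ref{ell}(b).

Let $\Pi=\R^n$. By the equality in \eqref{wmild}, $\Gamma_t*w$ is nonincreasing in $t$. Jensen's inequality then gives $t(\Gamma_t*w)^p\le w$. So $\Gamma_t*w\to0$ as $t\to\infty$, and
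$$
w=\Big(\int_0^\infty\Gamma_s\,ds\Big)*w^p .
$$
If $n\le2\alpha$, this kernel is identically $+\infty$, which is impossible as $w\not\equiv0$. If $n>2\alpha$, it is a positive multiple of $|x|^{2\alpha-n}$, and a multiple of $w$ contradicts Lemma \ref{ell}(a). This proves \eqref{claim}.

\emph{Step 5: covering.} Let $0<\rho\le1$ and $\rho_j=2^{-j}\rho$. We split $\R^n$ into the sets
$$
Z_0=\{\ell\ge\rho\},\qquad Z_j=\{\rho_j\le\ell<2\rho_j\}\quad(j\ge1).
$$
Let $\{x_{ji}\}_i$ be a maximal $\rho_j$-separated subset of $Z_j$. The balls $B(x_{ji},\rho_j)$ cover $Z_j$, and $\int_{B(x_{ji},\rho_j)}u^{p+1}\le\rho_j^{-\sigma}$. For $j\ge1$, \eqref{claim} gives
$$
\rho_j^{-\sigma}\le C\rho_j^{2\alpha}\int_{B(x_{ji},2K\rho_j)}u_t^2 .
$$
For fixed $j$ the balls $B(x_{ji},2K\rho_j)$ have bounded overlap, and on each of them $\omega$ is comparable to $\omega(x_{ji})$. The constants in these two facts depend only on $n,\alpha,K$. Summing over $i$ and $j$, we get
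$$
P\le C\rho^{-\sigma}\sum_i\omega^2(x_{0i})+C\sum_{j\ge1}\rho_j^{2\alpha}D\le C\rho^{-\sigma-n}+C\rho^{2\alpha}D .
$$
Since $\sigma+n=2\alpha\frac{p+1}{p-1}$, the choice $\rho^{2\alpha}=(1+D)^{-\frac{p-1}{2p}}$ gives \eqref{PD}.
\end{proof}

\section{Induction on scales}\label{sec3}

In this section $u$ and $M$ are as in Theorem \ref{the1.1}. We first iterate \eqref{dec1}, which resembles the recursion in \cite[Section 4]{RWW}, to bound $E$ at all scales. A corollary improves this bound to decay, and the theorem then follows from Duhamel's formula.

\begin{prop}\label{morrey}
Let $z_0=(x_0,t_0)$ with $\frac12\le t_0\le2$, and let $0<2r^{2\alpha}\le t_0$. Then
$$
E(z_0,r)+E_*(z_0,r)\le C(1+M).
$$
\end{prop}

\begin{proof}
Define $r_0$ by $2r_0^{2\alpha}=t_0$, so that $\frac14\le r_0^{2\alpha}\le1$. The time interval in $E(z_0,r_0)$ is $(0,t_0/2)\subset(0,1)$. Covering $\R^n$ by unit balls with bounded overlap, we obtain from \eqref{cond} that $E(z_0,r_0)\le CM$.

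Let $C_1$ be the constant in \eqref{dec1}. Since $\sigma>0$, we can fix $\lambda\in(0,1)$ with $C_1\lambda^\sigma\le\frac12$. With $r_k=\lambda^kr_0$ we have
$$
E(z_0,r_{k+1})\le\tfrac12E(z_0,r_k)+C_1\lambda^{-n}.
$$
By induction,
$$
E(z_0,r_k)\le2^{-k}E(z_0,r_0)+2C_1\lambda^{-n}\le C(1+M).
$$
For $r_{k+1}<r\le r_k$ we apply \eqref{dec1} with $\rho=r_k$ and $\mu=r$. The bound for $E_*$ then follows from \eqref{dec2}.
\end{proof}

\begin{coro}\label{small}
There is $c_1>0$, with $c_1^{2\alpha}\le\frac14$, such that the following holds. If $z_1=(x_1,t_1)$ with $\frac34<t_1<2$, if $R^{2\alpha}\le\min\{\frac14,2-t_1\}$, and if $0<\mu\le c_1R$, then
$$
E(z_1,\mu)\le C(1+M)\Big(\frac\mu R\Big)^{\frac{\sigma^2}{\sigma+2\alpha}} .
$$
\end{coro}

\begin{proof}
The bound for $E_*$ in Proposition \ref{morrey}, at the point $(x_1,t_1+\frac12R^{2\alpha})$ and the scale $R$, reads
\begin{equation}\label{diss}
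\int_{t_1-\frac12R^{2\alpha}}^{t_1}\int\omega_{x_1,R}^2\,u_t^2\le C(1+M)R^{-\sigma}.
\end{equation}
We choose an intermediate scale $\rho$ by
$$
\theta=\Big(\frac\mu R\Big)^{\frac\sigma{\sigma+2\alpha}},\qquad\rho=\frac\mu\theta,\qquad\text{so that}\quad\Big(\frac\rho R\Big)^\sigma=\theta^{2\alpha}.
$$
Take $c_1$ so small that $\theta^{2\alpha}\le\frac14$. Then $\rho\le R$ and $2\mu^{2\alpha}\le\frac12\rho^{2\alpha}\le\frac12R^{2\alpha}$. Since $\omega_{x_1,\rho}\le\omega_{x_1,R}$, we deduce from \eqref{dec3}, Proposition \ref{morrey} and \eqref{diss} that
$$
E(z_1,\mu)\le C\theta^\sigma(1+M)\Big[1+\theta^{-2\alpha}\Big(\frac\rho R\Big)^\sigma\Big]\le C\theta^\sigma(1+M).
$$
This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the1.1}]
Fix $\tau\in(1,2)$, and put
$$
d(t)=\min\{t-\tfrac34,\ \tau-t\},\qquad N=\sup_{3/4<t<\tau}d(t)^{\frac1{p-1}}\|u(t)\|_\infty .
$$
The number $N$ is finite, and we may assume that it is positive. Choose $t_1$ such that $d=d(t_1)$ and $m=\|u(t_1)\|_\infty$ satisfy $d^{1/(p-1)}m\ge N/2$. For $t_1-d/2\le t\le t_1$ we have $d(t)\ge d/2$, and so
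\begin{equation}\label{dbl}
\|u(t)\|_\infty\le C_2m,\qquad C_2=2^{\frac p{p-1}} .
\end{equation}
Define $R$ and $\mu$ by
$$
R^{2\alpha}=\frac d4,\qquad\mu^{2\alpha}=\frac{m^{1-p}}{4C_2^p}.
$$
Then $R^{2\alpha}\le\min\{\frac14,2-t_1\}$ and
\begin{equation}\label{ratio}
\Big(\frac\mu R\Big)^{2\alpha}=\frac1{C_2^p\,d\,m^{p-1}}\le CN^{1-p}.
\end{equation}
If $\mu>c_1R$, this gives $N\le C$.

Assume now that $\mu\le c_1R$. Then $2\mu^{2\alpha}\le d/2$. For $s\in(t_1-2\mu^{2\alpha},t_1-\mu^{2\alpha})$, it follows from \eqref{duh}, \eqref{dom}, \eqref{kernel} and \eqref{dbl} that
$$
|u(x,t_1)|\le C\mu^{-n}\int\omega_{x,\mu}^2(y)\,|u(y,s)|\,dy+2\mu^{2\alpha}(C_2m)^p
$$
for almost every $x$. The last term equals $m/2$. We average in $s$, apply H\"older's inequality and take the essential supremum in $x$. This yields
$$
\frac m2\le C\mu^{-\frac{2\alpha}{p-1}}\sup_xE\big((x,t_1),\mu\big)^{\frac1{p+1}}\le Cm\,\sup_xE\big((x,t_1),\mu\big)^{\frac1{p+1}} .
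$$
Hence, by Corollary \ref{small} and \eqref{ratio},
$$
c\le\sup_xE\big((x,t_1),\mu\big)\le C(1+M)N^{-1/\kappa},\qquad\kappa=\frac{2\alpha(\sigma+2\alpha)}{(p-1)\sigma^2}.
$$

In both cases $N\le C(1+M)^\kappa$, uniformly in $\tau$. We let $\tau\to2$ and note that $\min\{t-\frac34,2-t\}\ge\frac14(2-t)$ for $1\le t<2$. The theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{the1.2}, \ref{the1.3} and \ref{the1.4}}\label{sec4}

It remains to verify the hypothesis \eqref{cond}. For Theorem \ref{the1.2} it comes from the initial data. For Theorem \ref{the1.3} it comes from the local energy inequality and Lemma \ref{slice}.

\begin{proof}[Proof of Theorem \ref{the1.2}]
Let $T\|u_0\|_\infty^{p-1}\le N_0$, and let $k$ be the least integer with $k\ge\max\{4,2pN_0\}$. Both \eqref{typeI} and the quantity $T\|u_0\|_\infty^{p-1}$ are invariant under \eqref{scal}, and the constants of Theorem \ref{the1.1} do not depend on $\Omega$. So we may assume that $T=k/2$. Then $\|u_0\|_\infty^{p-1}\le1/p$. By \eqref{duh} and \eqref{dom},
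$$
\|u(t)\|_\infty\le\|u_0\|_\infty+\int_0^t\|u(s)\|_\infty^p\,ds .
$$
Comparison with $y'=y^p$ gives $\|u(t)\|_\infty\le1$ on $[0,1]$.

Suppose that $0\le j\le k-4$ and $\|u(t)\|_\infty\le m_j$ on $[0,\frac j2+1]$. Theorem \ref{the1.1}, applied on the interval $(\frac j2,\frac j2+2)$, gives
\begin{equation}\label{step}
\|u(t)\|_\infty\le C\big(1+m_j^{p+1}\big)^\kappa\Big(\frac j2+2-t\Big)^{-\frac1{p-1}},\qquad\frac j2+1\le t<\frac j2+2 .
\end{equation}
In particular we obtain a bound $m_{j+1}$ on $[0,\frac{j+1}2+1]$ which depends only on $m_j,n,\alpha,p$. Starting from $m_0=1$, we reach a bound $m_{k-4}$ on $[0,T-1]$. Since $T=k/2$, this proves \eqref{typeI} on $[0,T-1]$. On $[T-1,T)$ the estimate is \eqref{step} with $j=k-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the1.3}]
Let $K$ be as in Lemma \ref{slice}. We first consider a nonnegative solution on the time interval $(-1,2)$, in a translate of $\lambda\Omega$ with $\lambda\ge K$, and show that
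\begin{equation}\label{unit}
\|u(1)\|_\infty\le C .
\end{equation}
Put $\nu=\frac{2p}{p+1}>1$. By \eqref{LP} and \eqref{PD},
$$
|L'|\le2L^{\frac12}D^{\frac12}\le CP^{\frac1{p+1}}D^{\frac12}\le C(1+D)^{1/\nu}.
$$
Together with \eqref{Lup} and \eqref{PD}, this gives $\Phi\le\frac12G\le C(1+D)^{1/\nu}$. Thus $D\ge c\,\Phi_+^\nu-1$, where $\Phi_+=\max\{\Phi,0\}$. By \eqref{loc} and Young's inequality,
$$
\Phi'\le-c\,\Phi_+^\nu+C\quad\text{on }(-1,2).
$$
For large $C_3$, the function $C_3\big(1+(t+\frac12)^{-1/(\nu-1)}\big)$ is a supersolution of this inequality on $(-\frac12,2)$, and it tends to $+\infty$ as $t\to-\frac12$. Hence $\Phi\le C$ on $[0,2)$, with a constant independent of $u$.

Now \eqref{ode}, with $t_1=0$ and $t_2=2$, gives $L(1)\le C$ and
$$
c_0\int_0^1P\,dt\le L(1)+C\le C .
$$
The same bound holds for every translate of $u$ in space. So \eqref{cond} holds with $M\le C$, and Theorem \ref{the1.1} gives \eqref{unit}.

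Now let $u$ be as in the theorem and $0<t<T$. Put
$$
r^{2\alpha}=\min\Big\{\frac t2,\ T-t,\ K^{-2\alpha}\Big\}.
$$
If $\Omega$ is $\R^n$ or a half-space we omit the last entry, since $r^{-1}\Omega$ is then a translate of $K\Omega$ for every $r$. The function $r^{2\alpha/(p-1)}u(rx,t+r^{2\alpha}(s-1))$ is a nonnegative solution in $r^{-1}\Omega$ for $s\in(-1,2)$. By \eqref{unit}, $\|u(t)\|_\infty\le Cr^{-2\alpha/(p-1)}$, and \eqref{univ} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the1.4}]
We apply Theorem \ref{the1.3} on the time interval $(s,\infty)$. Since $\delta_\Omega=0$, we get $\|u(t)\|_\infty\le C(t-s)^{-1/(p-1)}$ for all $s<t$. Letting $s\to-\infty$ gives $u(t)=0$.
\end{proof}

\appendix
\section{Proof of the weighted equation}\label{app}

Here we prove Lemma \ref{weq}. We shall use the inequality
\begin{equation}\label{conv}
\omega^2*\omega^2\le C\omega^2 .
\end{equation}
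It holds because $\omega^2$ is integrable and one of $|y|$, $|x-y|$ is at least $|x|/2$.

\begin{proof}[Proof of Lemma \ref{weq}]
\emph{Step 1: the operator $\cR$.} For $v\in C_c^\infty(\R^n)$ put $f=v/\omega$ and
$$
\cR v=\La(\omega f)-\omega\La f .
$$
If $\alpha=1$, then
$$
\cR v=-2\nabla\log\omega\cdot\nabla v+\big(2|\nabla\log\omega|^2-\omega^{-1}\Delta\omega\big)v .
$$
The coefficients are bounded, so \eqref{comm} holds.

If $\alpha<1$, then
$$
\cR v(x)=c_{n,\alpha}\,\mathrm{p.v.}\int\frac{q(x,y)\,v(y)}{|x-y|^{n+2\alpha}}\,dy,\qquad q(x,y)=\frac{\omega(x)}{\omega(y)}-1 .
$$
The part of the integral over $|x-y|\ge1$ is bounded by $C\omega\,(\omega^2*|f|)+C\,\omega^2*|v|$. The second term has $L^2$ norm at most $C\|v\|_2$. For the first, the Cauchy--Schwarz inequality and \eqref{conv} give
\begin{equation}\label{wconv}
\int\omega^2\big(\omega^2*|f|\big)^2\le C\int\omega^2\big(\omega^2*f^2\big)=C\int f^2\,(\omega^2*\omega^2)\le C\|\omega f\|_2^2 .
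\end{equation}
For $|x-y|<1$ we have
$$
|q(x,y)|\le C|x-y|,\qquad|q(x,y)-\nabla\log\omega(x)\cdot(x-y)|\le C|x-y|^2 .
$$
We write $v(y)=v(x)+(v(y)-v(x))$. By symmetry, the first summand contributes at most $C|v(x)|$. By the Cauchy--Schwarz inequality, the second contributes at most
$$
C\bigg(\int\frac{|v(x)-v(y)|^2}{|x-y|^{n+2\alpha}}\,dy\bigg)^{1/2},
$$
whose $L^2$ norm is $C\fa(v,v)^{1/2}$ by \eqref{form}. This proves \eqref{comm}.

In both cases $\cR$ extends to $H^\alpha(\R^n)$. Multiplication by $\omega$ is bounded on $H^\alpha(\R^n)$ and on $V$. By density,
\begin{equation}\label{id}
\fa(\omega f,\psi)=\fa(f,\omega\psi)+\langle\cR(\omega f),\psi\rangle\qquad\text{for all }f,\psi\in H^\alpha(\R^n).
\end{equation}

\emph{Step 2: the equation for $v$.} We restrict $\cR v$ to $\Omega$ and keep the same notation. By \eqref{comm}, $\|\cR v\|_2\le\varepsilon\|Av\|_2+C_\varepsilon\|v\|_2$ on $D(A)$. Hence $-A+\cR$, with domain $D(A)$, generates an analytic semigroup $U(t)$ on $L^2(\Omega)$ \cite[Section 3.2]{Pa}. By \eqref{id}, if $f\in D(A)$, then $\omega f\in D(A)$ and $(A-\cR)(\omega f)=\omega Af$. Thus $t\mapsto\omega S(t)f$ solves the Cauchy problem for $-A+\cR$, and
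\begin{equation}\label{conj}
\omega S(t)f=U(t)(\omega f).
\end{equation}
For fixed $t>0$, inequalities \eqref{kernel}, \eqref{dom} and \eqref{wconv} give $\|\omega S(t)f\|_2\le C_t\|\omega f\|_2$. By density, \eqref{conj} holds whenever $\omega f\in L^2(\Omega)$.

Let $u$ be a solution, $v=\omega u$ and $g=\omega|u|^{p-1}u$. By \eqref{duh} and \eqref{conj},
$$
v(t)=U(t-s)v(s)+\int_s^tU(t-\tau)g(\tau)\,d\tau .
$$
We now use the regularity theory of analytic semigroups \cite[Section 4.3]{Pa}. As a function of time with values in $L^2$, $g$ is locally bounded, and therefore $v$ is locally H\"older continuous. Since $u$ is bounded on compact time intervals, $g$ is then locally H\"older continuous too. Consequently $v\in C^1(I;L^2(\Omega))\cap C(I;D(A))$, and \eqref{veq} holds.

\emph{Step 3: the unweighted forms.} Let $\alpha<1$, and let $\varphi\in V$ have bounded support. Then $\varphi/\omega\in V$, and \eqref{veq} gives
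$$
\fa(v,\varphi/\omega)-\langle\cR v,\varphi/\omega\rangle=\int\big(|u|^{p-1}u-u_t\big)\varphi .
$$
Let $\chi_j=\chi(\cdot/j)$, where $\chi\in C_c^\infty(\R^n)$ equals $1$ on $B(1)$. Since $\chi_jv\to v$ in $H^\alpha$, identity \eqref{id} with $f=\chi_ju$ shows that the left hand side equals $\lim_j\fa(\chi_ju,\varphi)$. This limit is $\fa(u,\varphi)$, because the functions $(1-\chi_j)u$ are uniformly bounded and vanish on $B(j)$. We have proved \eqref{weak}, and with it the equality case of \eqref{sub}.

Finally let $u\ge0$ and $0\le\varphi\in C_c^\infty(\R^n)$. By \eqref{duh} and \eqref{dom}, for small $h>0$,
$$
\int\big(u(t+h)-u(t)\big)\varphi\le\int u(t)\,(\Gamma_h*\varphi-\varphi)+\int_0^h\!\!\int u^p(t+s)\,(\Gamma_{h-s}*\varphi)\,dx\,ds .
$$
We divide by $h$ and let $h\to0$. Since $h^{-1}(\Gamma_h*\varphi-\varphi)\to-\La\varphi$ in $L^1(\R^n)$, we obtain \eqref{sub}.
\end{proof}

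\end{document}
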